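\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thm}{Theorem}
\def\mcC{\mathcal{C}}
\def\mcE{\mathcal{E}}
\def\mcF{\mathcal{F}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\bG{\mathbb{G}}
\def\bR{\mathbb{R}}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}

\begin{document}
\title[Percolation clusters of Sierpinski carpets]{Random walks on percolation clusters of Sierpinski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quenched invariance principle and a local limit theorem for random walks among independent conductances, which may vanish, on generalized Sierpinski carpet graphs. The limit is the Brownian motion of Barlow and Bass, and the time scale is that of the undamaged carpet. In the plane the result holds whenever there is an infinite cluster. In every dimension it holds when the density of open edges is close to one.
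\end{abstract}
\maketitle

\section{Introduction}\label{sec1}
The subject of this paper is the random walk on a Sierpinski carpet that has been damaged at random.

To describe the model, let $K\subset[0,1]^d$ be a generalized Sierpinski carpet, made of $N$ copies of itself scaled by $1/k$. The unbounded carpet $\bigcup_nk^nK$ is a union of translates of $K$. Take these as vertices, and join two of them when they share a face. This gives an infinite graph $\bG$. We delete each edge independently with probability $1-p$, and give the remaining, \emph{open}, edges independent conductances. The walk $X$ waits at a vertex for an exponential time of mean one, and then crosses an edge chosen with probability proportional to its conductance.\vspace{0.2cm}

Analysis on fractals grew out of models for transport in disordered media \cite{AO}. On carpets, Brownian motion was constructed by Barlow and Bass \cite{BB1,BB2}, and by Kusuoka and Zhou \cite{KZ}. Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} showed that the local symmetries of $K$ determine it. It crosses a distance $k^n$ in a time of order $\tau^n$, for a constant $\tau$ attached to $K$. Cao and Qiu \cite{CQ} asked how much geometric rigidity such a diffusion needs, and showed that the cells may leave the grid. All these constructions use networks that are exactly self-similar and symmetric. This leaves a basic question about their physical meaning: do the motion and its exponents survive disorder at the microscopic scale?

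On $\mathbb Z^d$ the answer is well known. It consists of Barlow's heat kernel bounds \cite{B}, the quenched invariance principle \cite{SS,BeB,MP}, and the local limit theorem \cite{BH}. The scaling limit is obtained there from the ergodic theorem for translations, by correcting the linear coordinate functions. Neither tool exists on a carpet. On fractals, random conductances have been homogenized in the finitely ramified case \cite{KK,CHK}, where renormalization acts in finite dimension. For carpets, the homogenization results we know concern deterministic conductances: the bounds of \cite{BHHW}, the convergence of resistances proved by Cao and Chen \cite{CC}, and the recent work of Cao, Chen and Qiu \cite{CCQ} on anisotropic diffusion. Percolation on planar carpet lattices was studied in \cite{Ku,HW}.\vspace{0.2cm}

We show that Brownian motion on the carpet is universal.

\begin{thm}\label{thm1}
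Let $K\subset\bR^d$ be a generalized Sierpinski carpet. Let the edges of $\bG$ carry i.i.d. conductances $\omega_e\in\{0\}\cup[\lambda,1]$, where $\lambda>0$, and put $p=\bP(\omega_e>0)$. Assume one of the following.

(i). $d=2$, and an infinite open cluster exists with positive probability.

(ii). $p>p_0$, where $p_0<1$ is a constant depending only on $K$.

\noindent Then there is a constant $D>0$ such that, for almost every $\omega$, there is exactly one infinite open cluster, and for every starting point in it,
\[(k^{-n}X_{\tau^nt})_{t\geq0}\ \Longrightarrow\ (\widetilde B_{Dt})_{t\geq0}\qquad\text{as }n\to\infty.\]
Here $\widetilde B$ is Brownian motion on the unbounded carpet, started at the origin.
\end{thm}

Theorem \ref{thm52} adds a uniform local limit theorem and the convergence of eigenvalues on the compact carpet. The convergence is along the full sequence, and there is no restriction on the spectral dimension. To our knowledge this is the first scaling limit for random conductances on an infinitely ramified fractal graph, even when $p=1$. In the plane, (i) cannot be weakened. For $d\geq3$ we do not reach the whole supercritical phase; what we need is the finite size criterion of Lemma \ref{lemmaA1}. The off-grid carpets of \cite{CQ} are not treated.

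The proof has two main parts. The first is a H\"older estimate on the cluster. We show that a fixed flow on the carpet can be diverted around the closed edges at a bounded cost. This yields a trace inequality for the energy measures of cutoff functions, and with it the truncation method of Stampacchia \cite{St} applies. The decay of these energy measures comes from \cite{BBK}; its use for trace inequalities is stressed in \cite{An}. The second part replaces the ergodic theorem. The H\"older estimate shows that no edge has much influence on the energy, so the subsequential $\Gamma$-limits are not random. They therefore have all the symmetries of the \emph{law} of $\omega$, and \cite{BBKT} identifies them up to a constant. The use of $\Gamma$-limits follows \cite{CQ}, and removing their randomness through independence goes back to \cite{DM}. To fix the constant we compare two scales, following an idea of \cite{CC} that rests on the boundary energy estimates of \cite{HK}.\vspace{0.2cm}

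The paper is arranged as follows. Section \ref{sec2} describes the carpets and their clusters, under a supercriticality condition \textbf{(S)}. In Section \ref{sec3} we construct the limit forms, assuming a H\"older estimate \textbf{(H)}, which is then proved in Section \ref{sec4}. In Section \ref{sec5} we identify the limit and prove the main theorems. Condition \textbf{(S)} is verified in Appendix \ref{appA}.

The letters $c,C$ stand for positive constants that may change from line to line. They depend on $K$ and the law of $\omega_e$, but not on $n$ or $\omega$.

\section{Geometry of carpets and their clusters}\label{sec2}
We begin with the carpets of \cite{BB2,BBKT}. Let $\square=[0,1]^d$.

\begin{definition}\label{def21}
Let $d\geq2$, $k\geq3$ and $N<k^d$. Let $\Psi_i(x)=x/k+c_i$, $1\leq i\leq N$, map $\square$ onto distinct cubes of the $1/k$ grid of $\square$. Let $F_n$ be the union of the images of $\square$ under all compositions of $n$ of these maps. Assume:

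\noindent\emph{(Symmetry).} $F_1$ is invariant under the isometries of $\square$.

\noindent\emph{(Connectivity).} The interior of $F_1$ is connected.

\noindent\emph{(Non-diagonality).} The cubes of $F_n$ that contain any given point are connected through $(d-1)$-dimensional faces.

\noindent\emph{(Borders included).} $F_1$ contains the one-dimensional edges of $\square$.

Then $K=\bigcap_nF_n$ is a \emph{generalized Sierpinski carpet}.
\end{definition}

\textbf{Basic settings and notations.}

(1). An \emph{$n$-cell} is a set $Q=\Psi_QK$, where $\Psi_Q$ is a composition of $n$ of the maps. Let $V_n$ be the set of $n$-cells. Two $n$-cells \emph{touch} if they intersect, and we write $Q\sim Q'$ if their cubes share a $(d-1)$-dimensional face. For $Q\in V_j$, let $Q^s$ be the union of the $j$-cells reached from $Q$ in at most $s$ touching steps. For $n\geq j$, the $n$-cells in $Q^s$ are connected for $\sim$. Distances are taken in the sup norm, so points of $K$ at distance less than $k^{-j}$ from $Q^s$ lie in $Q^{s+1}$.

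(2). When $(V_n,\sim)$ is used as a graph, its vertices are written $x,y$, and $x$ is placed at $\Psi_x(0)$. Put $B(x,s)=\{y\in V_n:|x-y|\leq sk^{-n}\}$. Unions of coarser cells are viewed as sets of vertices, and functions on $V_n$ as step functions on $K$. Let $\partial V_n$ consist of the $n$-cells that meet $\partial\square$. The graph $\bG$ is the increasing union of the graphs $k^nV_n$.

(3). Let $\mu$ be the normalized Hausdorff measure on $K$, let $f_Q$ be the $\mu$-average of $f$ on $Q$, and let $A_nf(x)=f_x$ for $x\in V_n$. For $f:V_n\to\bR$, let $|\nabla f|(x)$ be the maximum of $|f(y)-f(x)|$ over the $y$ touching $x$.\vspace{0.2cm}

We use three known facts about the standard form on $K$.\vspace{0.1cm}

\textbf{(A1).} (\cite{BBKT}, \cite[Sections 4, 5]{Hi}, \cite{Ka}.) \emph{There are a strongly local regular Dirichlet form $(\mcE,\mcF)$ on $L^2(K,\mu)$, invariant under the isometries of $\square$, and $\rho>0$ with $\tau:=N\rho>1$, such that the following holds. A continuous $f$ belongs to $\mcF$ if and only if every $f\circ\Psi_i$ does. For $f\in\mcF$, the energy measure $\Gamma(f)$ does not charge the boundary of any grid cube, and $\Gamma(f)(Q)=\rho^j\mcE(f\circ\Psi_Q)$ for $Q\in V_j$.}\vspace{0.1cm}

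\textbf{(A2).} \emph{The associated diffusion $B$, with generator $\Delta$, is Feller, has a spectral gap, and has a continuous heat kernel $p_t$. There is $\kappa>0$, with $k^\kappa\leq\tau$, such that for all $P\in V_j$ and $i\geq j$:}

\emph{(1). If $|\Delta u|\leq M$, then $u$ is continuous, and for every $i$-cell $Q\subset P^1$,}
\[\osc(u,Q)\leq Ck^{-\kappa(i-j)}\big(\rho^{-j/2}\Gamma(u)(P^2)^{1/2}+M\tau^{-j}\big).\]

\emph{(2). For $0\leq s\leq4$ there is a continuous \emph{cutoff} $\psi\in\mcF$, $0\leq\psi\leq1$, equal to $1$ on $P^s$ and to $0$ at distance more than $k^{-j}/2$ from $P^s$, with $\Gamma(\psi)(Q)\leq C\rho^ik^{-\kappa(i-j)}$ for all $i\geq j$ and $Q\in V_i$.}\vspace{0.1cm}

These are standard consequences of the sub-Gaussian heat kernel bounds of \cite{BB2,BBKT}. Part (1) combines the Poincar\'e, mean value and Harnack inequalities with the exit time bound; see \cite{GHL}. Part (2) is the cutoff Sobolev inequality of \cite{BBK} applied to the constant function.\vspace{0.1cm}

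\textbf{(A3).} \emph{Let $\mcE^{(j)}$, $j\geq0$, be Dirichlet forms with domain $\mcF$, each comparable to $\mcE$ and invariant under the isometries of $\square$. If}
\begin{equation}\label{eq21}
\mcE^{(0)}(f)=\rho^j\sum_{Q\in V_j}\mcE^{(j)}(f\circ\Psi_Q)\qquad\text{for all }j\geq0,\ f\in\mcF,
\end{equation}
\emph{then $\mcE^{(0)}$ is a constant multiple of $\mcE$.}\vspace{0.1cm}

Indeed, $\mcE^{(0)}$ is regular and conservative by comparability. By \eqref{eq21} it is local, and invariant under the local symmetries of $K$ in the sense of \cite[Definition 2.15]{BBKT}. By \cite[Theorem 1.2]{BBKT} such a form is unique up to a constant.

Part (c) of the next lemma says that neighbouring cells are joined by a flow whose energy is well spread out.

\begin{lemma}\label{lemma22}
(a). For $f\in\mcF$ and $Q\sim Q'$ in $V_j$, we have $\rho^j(f_Q-f_{Q'})^2\leq C\,\Gamma(f)(Q\cup Q')$.

(b). For $f\in L^2(K,\mu)$, we have $\mcE(f)\leq C\sup_j\rho^j\sum_{Q\sim Q'\in V_j}(f_Q-f_{Q'})^2$, where $\mcE=\infty$ off $\mcF$.

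(c). For $Q\sim Q'$ in $V_j$ and $n\geq j$, there are weights $\nu(x)\geq0$ on the $n$-cells in $Q\cup Q'$, with $\sum\nu\leq C$ and $\max\nu\leq Ck^{-\kappa(n-j)}$, such that for all $f:V_n\to\bR$,
\[\rho^{j/2}|f_Q-f_{Q'}|\leq C\rho^{n/2}\sum_x\nu(x)^{1/2}|\nabla f|(x).\]
\end{lemma}
\begin{proof}
Let $K_1,K_2$ be the first two $1$-cells along the first axis. By the spectral gap there is $h\in\mcF$ with
\begin{equation}\label{eq22}
\mcE(h,g)=g_{K_1}-g_{K_2}\qquad\text{for all }g\in\mcF.
\end{equation}
Testing with $g=(h\vee s)\wedge t$ gives $\Gamma(h)(s<h<t)\leq t-s$. As $|\Delta h|\leq N$, \textbf{(A2)}-(1) gives $\Gamma(h)(y)\leq\osc(h,y)\leq Ck^{-\kappa i}$ for $y\in V_i$.

Fold $K$ onto $K_1\cup K_2$ by reflections in grid hyperplanes, and then map $K_1\cup K_2$ onto $Q\cup Q'$ by a similarity. Call this map $\varphi$. For continuous $g\in\mcF$, \textbf{(A1)} gives $g\circ\varphi\in\mcF$, and $g_Q-g_{Q'}=\mcE(h,g\circ\varphi)$. Each $n$-cell $x\subset Q\cup Q'$ is the image of at most $N$ cells $y\in V_{n-j+1}$; let $\nu_0(x)$ be the sum of their masses $\Gamma(h)(y)$. The Cauchy--Schwarz inequality on each $y$ gives
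\begin{equation}\label{eq23}
\rho^{j/2}|g_Q-g_{Q'}|\leq C\sum_x\nu_0(x)^{1/2}\,\Gamma(g)(x)^{1/2}.
\end{equation}
Taking $n=j$ proves (a) for continuous functions, and so for all $f\in\mcF$.

Normalize the cutoffs of the $n$-cells to a partition of unity $\{\psi_x\}$, and put $I_nf=\sum_xf(x)\psi_x$. Then $\Gamma(I_nf)(x)\leq C\rho^n|\nabla f|(x)^2$, and $|I_nf-f(x)|\leq|\nabla f|(x)$ on $x$. Since $I_jA_jf\to f$ in $L^2$, (b) follows from the lower semicontinuity of $\mcE$. For (c), apply \eqref{eq23} to $g=I_nf$ and take $\nu=\nu_0+N^{j-n}$. The second term accounts for the difference between the averages of $f$ and $I_nf$, because $N^{j-n}\leq\rho^{n-j}$.
\end{proof}

Now let the edges of each $V_n$ carry independent conductances $\omega_{xy}$ with the law in Theorem \ref{thm1}. Our almost sure statements come from the Borel--Cantelli lemma. So they hold however the configurations for different $n$ are coupled.

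\begin{definition}\label{def23}
(a). A vertex of $V_n$ \emph{escapes at level $j$} if an open path joins it to a vertex at distance at least $k^{-j}/4$. Let $\mcC_n$ be the union of the open clusters of diameter at least $1/4$.

(b). A $j$-cell $Q$, $j\leq n$, is \emph{good} if every $j$-cell in $Q^1$ contains a vertex that escapes at level $j$, and any two such vertices in $Q^1$ are joined by an open path in $Q^3$. Otherwise it is \emph{bad}. This depends only on the edges in $Q^3$. Put
\[q_i=\sup\big\{\bP(Q\text{ is bad}):n\geq i\vee1,\ Q\in V_{n-i}\big\}.\]

(c). For $x\in V_n$, let $R(x)$ be the least $k^i$, $0\leq i\leq n$, such that for every $i\leq l\leq n$, all $(n-l)$-cells meeting $B(x,2k^{l+1})$ are good. If there is none, put $R(x)=k^{n+1}$.
\end{definition}

All we need to know about the percolation is the following condition.\vspace{0.1cm}

\textbf{(S).} \emph{$q_i\leq C\exp(-k^{ci})$ for all $i\geq0$.}

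\begin{proposition}\label{prop24}
Each of the assumptions (i), (ii) in Theorem \ref{thm1} implies \textbf{(S)}.
\end{proposition}

The proof is in Appendix \ref{appA}. We assume \textbf{(S)} from now on. It gives $\bP(R(x)>s)\leq C\exp(-s^c)$.

\begin{lemma}\label{lemma25}
Suppose $R(x)\leq k^{n-2}$.

(a). $\mcC_n$ is a single open cluster, and it meets $B(x,R(x))$.

(b). Any two vertices of $\mcC_n$ in $B(x,3R(x))$ are joined by an open path in $B(x,CR(x))$.

(c). If $x\notin\mcC_n$, then the open cluster of $x$ lies in $B(x,R(x))$.
\end{lemma}
\begin{proof}
Let $R(x)=k^i$, and let $Q_l$ be the $(n-l)$-cell containing $x$. Since $Q_n=K$ is good, $\mcC_n$ is a single cluster. We claim that for $i\leq l\leq n$, every vertex of $Q_l^1$ that escapes at level $n-l$ lies in $\mcC_n$. This is clear for $l=n$. For $l<n$, the $(n-l)$-cells in $Q_{l+1}^1$ are good and connected. So all their vertices that escape at level $n-l$ are joined to each other. One of them escapes at level $n-l-1$, because $Q_{l+1}$ is good. The claim follows by downward induction, and the case $l=i$ gives (a) and (c). For (b), note that $B(x,3R(x))\subset Q_{i+1}^1$, that $Q_{i+1}$ is good, and that vertices of $\mcC_n$ escape at every level $j\geq1$.
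\end{proof}

We use two speed measures. Let either $\sigma_x=1$ for all $x$, or $\sigma_x=\sum_y\omega_{xy}$ for all $x$, and put $\mu_n=N^{-n}\sum_{x\in\mcC_n}\sigma_x\delta_x$.

\begin{lemma}\label{lemma26}
For each choice of $\sigma$ there is $\theta>0$ such that, almost surely, $\mu_n(Q)\to\theta\mu(Q)$ for every cell $Q$.
\end{lemma}
\begin{proof}
For $i\leq n$, each $(n-i)$-cell is a copy of $V_i$. Let $\mu_{n,i}$ be defined like $\mu_n$, after deleting all edges between these copies and using the large clusters of each copy. Put $s=k^{i/2}$, with $i$ large. Suppose that $x$ is more than $2s$ lattice steps from the faces of its copy, and that $R(x)\leq s$ both in that copy and in $V_n$. By Lemma \ref{lemma25}, each measure charges $x$ exactly when an open path from $x$ leaves $B(x,s)$. So they agree at $x$. The proportion of vertices near the faces is at most $Ck^{-ci}$, since fewer than $N$ of the $1$-cells meet a given face of $\square$. Hence
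\[\bE\|\mu_n-\mu_{n,i}\|_{TV}\leq Ck^{-ci}.\]
It follows that $\theta_n=\bE\mu_n(V_n)$ satisfies $|\theta_n-\theta_i|\leq Ck^{-ci}$, and converges to some $\theta$. By Lemma \ref{lemma25} (a) and the tail bound for $R(x)$, $\theta>0$. Now take $i=\lfloor n/2\rfloor$. Then $\mu_{n,i}(Q)$ is a sum of independent terms, with mean $\theta_i\mu(Q)$ and variance at most $CN^{i-n}$. The Markov and Chebyshev inequalities give summable bounds.
\end{proof}

\section{A limit form of the random energies}\label{sec3}
In this section we construct the limit forms, and postpone the proof of one estimate. For a function $f$ on $\mcC_n$ or on $V_n$, put
\[\mcE_n(f)=\rho^n\sum_{x\sim y}\omega_{xy}\big(f(x)-f(y)\big)^2,\qquad \Delta_nf(x)=\frac{\tau^n}{\sigma_x}\sum_y\omega_{xy}\big(f(y)-f(x)\big),\]
where the first sum is over the edges in the domain of $f$. On $\mcC_n$, the operator $\Delta_n$ is the generator of $\mcE_n$ in $L^2(\mu_n)$. We write $\mcE_n(f;A)$ for the contribution of the edges in $A\cap\mcC_n$. Let $\pi(x)$ be a vertex of $\mcC_n$ nearest to $x$, and extend functions from $\mcC_n$ to $V_n$ by $\bar f=f\circ\pi$.

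By \textbf{(S)}, we can fix $b$ so that the event $\Omega^0_n=\{\max_xR(x)\leq n^b\}$ fails with probability at most $Ce^{-n^2}$. Below, $n$ is always large.

\begin{proposition}\label{prop31}
There are $\delta>0$ and events $\Omega_n\subset\Omega_n^0$, with $\bP(\Omega_n^c)\leq Ck^{-cn}$, on which the following holds. For $i\leq n$, any union $A$ of $i$-cells and any $f:\mcC_n\to\bR$,
\begin{equation}\label{eq31}
\rho^i\sum_{Q\sim Q'\in V_i,\ Q,Q'\subset A}(\bar f_Q-\bar f_{Q'})^2\leq L_i\,\mcE_n(f;A^+).
\end{equation}
Here $A^+=\bigcup_{x\in A}B(x,Cn^b)$, and $L_i=C$ if $i\leq\delta n$, $L_i=n^C$ otherwise.
\end{proposition}
\begin{proof}
On $\Omega_n^0$, if $y$ touches $x$, then $\pi(x)$ and $\pi(y)$ lie in $B(x,3R(x))$. By Lemma \ref{lemma25} (b),
\begin{equation}\label{eq32}
\rho^n|\nabla\bar f|(x)^2\leq CR(x)^d\,\mcE_n\big(f;B(x,CR(x))\big).
\end{equation}
Put $e(x)=R(x)^{-d-1}\mcE_n(f;B(x,CR(x)))$. Since $\sum_{z\in\mathbb Z^d}(1+|z|)^{-d-1}<\infty$, we have $\sum_{x\in A}e(x)\leq C\mcE_n(f;A^+)$. Lemma \ref{lemma22} (c) and the Cauchy--Schwarz inequality give
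\[\rho^i(\bar f_Q-\bar f_{Q'})^2\leq CZ\sum_{x\in Q\cup Q'}e(x),\qquad Z=\sum_x\nu(x)R(x)^{2d+1}.\]
On $\Omega_n^0$ we always have $Z\leq n^C$. It remains to show that $Z\leq C$ for all pairs with $i\leq\delta n$.

Let $\xi_l(x)$ be the indicator that a bad $(n-l)$-cell meets $B(x,2k^{l+1})$. Then
\[Z\leq Z':=\sum_x\nu(x)\Big(1+\sum_{l=0}^nk^{(l+1)(2d+1)}\xi_l(x)\Big).\]
We have $\bE\xi_l(x)\leq Cq_l$, and $\xi_l(x),\xi_l(y)$ are independent unless $y\in B(x,Ck^l)$. So $\Var\sum_x\nu(x)\xi_l(x)\leq Ck^{dl}q_l\max\nu$. Summing the means and the standard deviations over $l$, we get $\bE Z'\leq C$ and $\Var Z'\leq Ck^{-\kappa(n-i)}$. Thus $\bP(Z>C+1)\leq Ck^{-\kappa(n-i)}$. There are at most $CN^{\delta n}$ pairs with $i\leq\delta n$, so a small $\delta$ will do.
\end{proof}

The $(i+1)$-cells in an $i$-cell are connected. So, for $i<n$, \eqref{eq31} implies
\begin{equation}\label{eq33}
\sum_{Q\in V_i,\ Q\subset A}\max_Q|A_{i+1}\bar f-A_i\bar f|^2\leq CL_{i+1}\rho^{-i}\mcE_n(f;A^+).
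\end{equation}
Since $L_i\leq C(1+i)^C$, summing over $i\geq j$ gives
\begin{equation}\label{eq34}
\|\bar f-A_j\bar f\|^2_{L^2(\mu)}\leq C(1+j)^C\tau^{-j}\mcE_n(f).
\end{equation}

We write $f_n\to f$ if $\bar f_n\to f$ in $L^2(K,\mu)$. Almost surely, $\Omega_n$ holds for all large $n$, and \eqref{eq34} and Lemma \ref{lemma26} yield three facts.

(1). If $\mcE_n(f_n)+\|f_n\|^2_{L^2(\mu_n)}$ is bounded, then $f_n$ has a convergent subsequence.

(2). If $f_n\to f$ and $g\in L^2(\mu)$, then $\|f_n-A_ng\|^2_{L^2(\mu_n)}\to\theta\|f-g\|^2_{L^2(\mu)}$.

(3). If $\mcE_n(f_n)$ is bounded, then $f_n\to f$ if and only if $\|f_n-A_nf\|_{L^2(\mu_n)}\to0$.

\noindent Here (2) holds because $\mu_n$, viewed as a step density, is bounded and converges weakly to $\theta$, and (3) follows from (1) and (2).

We say that $\mcE_n$ \emph{$\Gamma$-converges} to $\mcE'$ if $\mcE'(f)\leq\liminf\mcE_n(f_n)$ whenever $f_n\to f$, and every $f$ is the limit of a sequence with $\mcE_n(f_n)\to\mcE'(f)$. In that case, (1) and (2) show that for $g\in C(K)$,
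\begin{equation}\label{eq35}
\min_f\big\{\mcE_n(f)+\|f-A_ng\|^2_{L^2(\mu_n)}\big\}\to\min_f\big\{\mcE'(f)+\theta\|f-g\|^2_{L^2(\mu)}\big\},
\end{equation}
and that the minimizers converge, together with their energies. The minimizer on the left solves $u-\Delta_nu=A_ng$, so $|u|\leq\|g\|_\infty$. The estimate we postpone is the following.\vspace{0.1cm}

\textbf{(H).} \emph{There is $\gamma>0$ such that, on $\Omega_n$, for all $u:\mcC_n\to\bR$ and $x,y\in\mcC_n$,}
\[|u(x)-u(y)|\leq C\big(\|u\|_\infty+\|\Delta_nu\|_\infty\big)\big(|x-y|+k^{-\delta n/2}\big)^\gamma.\]

Given \textbf{(H)}, the minimizers in \eqref{eq35} converge uniformly on $\mcC_n$ to a continuous function. For $g\in C(K)$, put
\[\Phi_n(g)=\min\big\{\mcE_n(f)+\|f-A_ng\|^2_{L^2(\mu)}:f:V_n\to\bR\big\}.\]
The minimization splits over the open clusters. On $\Omega^0_n$ those other than $\mcC_n$ have diameter at most $Cn^bk^{-n}$. Taking $f$ constant on each shows that they contribute $o(1)$. So $\Phi_n(g)$ differs by $o(1)$ from the left side of \eqref{eq35} with $\sigma=1$.

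\begin{lemma}\label{lemma32}
Assume \textbf{(H)}. Almost surely, $\Phi_n(g)-\bE\Phi_n(g)\to0$ for every $g\in C(K)$.
\end{lemma}
\begin{proof}
Since $\Phi_n^{1/2}$ is a seminorm bounded by $\|g\|_\infty$, it suffices to treat one $g$ with $|g|\leq1$. Let $u$ be the minimizer. Then $|u|\leq1$ and $\mcE_n(u)\leq1$. Let $I_e\leq1$ be the positive part of the change in $\Phi_n(g)$ when the conductance of $e=\{x,y\}$ is resampled. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} states that $\Var\Phi_n(g)\leq\bE\sum_eI_e^2$.

Suppose $\Omega_n^0$ holds. If $x,y\in\mcC_n$, we use $u$ itself as a competitor, and bound $\rho^n(u(x)-u(y))^2$ by \eqref{eq32}. If, say, $y\notin\mcC_n$, we replace $u$ on the cluster of $y$ by the constant $u(x)$. This cluster has at most $n^C$ vertices. In both cases
\[I_e\leq n^C\big(\mcE_n(u;B(x,Cn^b))+N^{-n}\big),\qquad\text{and hence}\qquad\sum_eI_e\leq n^C.\]
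Let $[s,t]$ be the smallest interval containing the values of $u$ on $B(x,Cn^b)\cap\mcC_n$. Testing the equation for $u$ on $\mcC_n$ with $(u\vee s)\wedge t-s$ gives $\mcE_n(u;B(x,Cn^b))\leq2(t-s)$. On $\Omega_n$, \textbf{(H)} bounds this by $Ck^{-cn}$, so $\max_eI_e\leq Ck^{-cn}$. Therefore
\[\Var\Phi_n(g)\leq n^C\big(k^{-cn}+\bP(\Omega_n^c)\big)+CN^ne^{-n^2},\]
which is summable.
\end{proof}

\begin{theorem}\label{thm33}
Assume \textbf{(H)}. Let $n\to\infty$ along a sequence on which $\bE\Phi_n(g)$ converges for every $g\in C(K)$.

(a). Almost surely, $\mcE_n$ $\Gamma$-converges to a non-random Dirichlet form $\mcE'$ with domain $\mcF$. It satisfies $c\mcE\leq\mcE'\leq C\mcE$, and is invariant under the isometries of $\square$.

(b). Almost surely, for every $f\in\mcF$ there are $v_n:V_n\to\bR$ with
\[v_n=A_nf\text{ on }\partial V_n,\qquad\|v_n-A_nf\|_{L^2(\mu)}\to0,\qquad\limsup\mcE_n(v_n)\leq\mcE'(f).\]
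\end{theorem}
\begin{proof}
(a). Fix a typical $\omega$. By \cite[Theorems 8.5 and 11.10]{D}, every subsequence has a further subsequence that $\Gamma$-converges to a lower semicontinuous quadratic form $\mcE'$. It is Markovian, because truncation commutes with $f\mapsto\bar f$. By Lemma \ref{lemma22} (a), $\mcE_n(A_nf)\leq C\mcE(f)$, so $\mcE'\leq C\mcE$ by fact (3). Passing to the limit in \eqref{eq31} for fixed $i$, and using Lemma \ref{lemma22} (b), we get $\mcE'\geq c\mcE$.

By Lemma \ref{lemma32}, the right side of \eqref{eq35}, with $\sigma=1$, equals $\lim\bE\Phi_n(g)$. These numbers determine a resolvent of $\mcE'$, and hence $\mcE'$. So $\mcE'$ depends neither on $\omega$ nor on the further subsequence. It is invariant because $\bE\Phi_n$ is.

(b). First let $f$ be the minimizer on the right of \eqref{eq35} for some $g\in C(K)$, and let $u_n$ be the minimizers on the left. Extend $u_n$ to each remaining cluster by one of the values of $A_nf$ on that cluster. Then $\mcE_n(u_n)\to\mcE'(f)$ and $\|u_n-A_nf\|_\infty\to0$.

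Let $U_s$ be the $s$-neighbourhood of $\partial\square$. Choose a continuous $\psi\in\mcF$, $0\leq\psi\leq1$, equal to $1$ near $\partial\square$ and supported in $U_s$. Put
\[v_n=(1-A_n\psi)u_n+(A_n\psi)A_nf.\]
On each edge, the increment of $v_n$ is a convex combination of those of $u_n$ and $A_nf$, plus at most $\|u_n-A_nf\|_\infty$ times that of $A_n\psi$. By Lemma \ref{lemma22} (a),
\[\mcE_n(v_n)^{1/2}\leq\big(\mcE_n(u_n)+C\Gamma(f)(U_{2s})\big)^{1/2}+C\|u_n-A_nf\|_\infty\mcE(\psi)^{1/2}.\]
By \textbf{(A1)}, $\Gamma(f)(U_{2s})\to0$ as $s\to0$, and a diagonal argument proves (b) for this $f$.

Such functions are dense in $\mcF$, being the image of $C(K)$ under a resolvent. For general $f$, approximate it by such an $f'$, add $A_n(f-f')$ to the sequence for $f'$, and take a diagonal again.
\end{proof}

\section{An oscillation estimate and its application to \textbf{(H)}}\label{sec4}
We now prove \textbf{(H)}. The energy measure of a cutoff may be singular to $\mu$, so a Sobolev inequality for $\mu$ alone is not enough. We first prove one for all measures that decay as in \textbf{(A2)}-(2).

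Throughout this section $\Omega_n$ holds, $j\leq\delta n/2$, and $P\in V_j$.

\subsection{A trace inequality}
Fix $q>2$ so close to $2$ that $\rho^{1-q/2}k^{-\kappa}<1$.

\begin{lemma}\label{lemma41}
Let $\nu$ be a measure on the vertices of $P^3$ such that $\nu(Q)\leq C\rho^{i-j}k^{-\kappa(i-j)}$ for all $j\leq i\leq n$ and $Q\in V_i$. Then for $f:\mcC_n\to\bR$,
\[\|\bar f-\bar f_P\|^2_{L^q(\nu)}\leq C\rho^{-j}\mcE_n(f;P^4).\]
\end{lemma}
\begin{proof}
Put $E=\rho^{-j}\mcE_n(f;P^4)$, and note that $(P^3)^+\subset P^4$. By \eqref{eq31}, $|A_j\bar f-\bar f_P|^2\leq CE$ on $P^3$. For $j\leq i<n$, \eqref{eq33} and $q>2$ give
\[\begin{aligned}
\|A_{i+1}\bar f-A_i\bar f\|^q_{L^q(\nu)}&\leq\max_{Q\in V_i}\nu(Q)\cdot\big(CL_{i+1}\rho^{j-i}E\big)^{q/2}\\
&\leq C\big(\rho^{1-q/2}k^{-\kappa}\big)^{i-j}(L_{i+1}E)^{q/2}.
\end{aligned}\]
Since $j\leq\delta n/2$, we have $L_{i+1}\leq C(1+i-j)^C$. So the $q$-th roots are summable in $i$.
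\end{proof}

\subsection{Decay of oscillation}
In the next lemma, oscillations are taken over the vertices of $\mcC_n$.

\begin{lemma}\label{lemma42}
There is $\eps>0$ such that for every $u:\mcC_n\to\bR$,
\[\osc(u,P^1)\leq(1-\eps)\osc(u,P^6)+\eps^{-2}\tau^{-j}\|\Delta_nu\|_\infty.\]
\end{lemma}
\begin{proof}
We may assume that $0\leq u\leq1$ on $P^6$ and $|\Delta_nu|\leq\eps^2\tau^j$, and we must gain $\eps$ on $P^1$. Replacing $u$ by $1-u$ if necessary, we may also assume that $\bar u\geq\frac12$ on at least half of the vertices of $P$. On $P^6\cap\mcC_n$, put
\[U=u+\eps,\qquad v=\frac1{\Lambda}\log^+\frac1{2U},\qquad\Lambda=\log\frac1{2\eps}.\]
Then $0\leq v\leq1$, and $\bar v=0$ on half of $P$. As $v$ is a convex function of $u$, we have $-\Delta_nv\leq\tau^j$ on $P^5$ when $\eps$ is small.\vspace{0.1cm}

\textit{Step 1. The energy of $v$ is small.} This is Moser's logarithmic estimate. Let $\chi=A_n\psi$, with $\psi$ the cutoff of $P^4$, so that $\mcE_n(\chi)\leq C\rho^j$. On an edge $\{x,y\}$,
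\[(U_x-U_y)\Big(\frac{\chi_x^2}{U_x}-\frac{\chi_y^2}{U_y}\Big)=(\chi_x-\chi_y)^2-\Big(\chi_x\sqrt{\frac{U_y}{U_x}}-\chi_y\sqrt{\frac{U_x}{U_y}}\Big)^2.\]
In $P^4$ the last square is at least $(\log U_x-\log U_y)^2$. Summing over the edges of $\mcC_n$, we get
\[\mcE_n(\log U;P^4)\leq\mcE_n(\chi)+\int\frac{\chi^2|\Delta_nu|}{U}\,d\mu_n\leq C\rho^j.\]
Hence $\mcE_n(v;P^4)\leq C\rho^j\Lambda^{-2}$.\vspace{0.1cm}

\textit{Step 2. We show that $v\leq\frac12$ on $P^1$.} Let $\phi=A_n\psi'$, with $\psi'$ the cutoff of $P^1$. Define
\[\nu(x)=N^{j-n}+\rho^{n-j}\sum_{y\sim x}\big(\phi(x)-\phi(y)\big)^2,\qquad x\in P^3.\]
By Lemma \ref{lemma22} (a) and \textbf{(A2)}-(2), Lemma \ref{lemma41} applies to $\nu$. If $\bar f$ vanishes on half of $P$, that lemma also bounds $|\bar f_P|$, and so
\begin{equation}\label{eq41}
\|\bar f\|^2_{L^q(\nu)}\leq C\rho^{-j}\mcE_n(f;P^4).
\end{equation}
For $t>0$, let $w_t=(v+\phi-1-t)^+$ and $S_t=\{x\in\mcC_n:w_t(x)>0\}$. The function $w_t$ is supported in $P^2$, and we extend it by zero. It is at most $1$, and $\bar w_t$ vanishes on half of $P$. Moreover,
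\[\mcE_n(w_t)\leq\mcE_n(v,w_t)+\mcE_n(\phi,w_t)\leq\tau^j\mu_n(S_t)+\mcE_n(w_t)^{1/2}\big(\rho^j\nu(S_t)\big)^{1/2}.\]
Since $\tau^j\mu_n(S_t)\leq C\rho^j\nu(S_t)$, we get $\rho^{-j}\mcE_n(w_t)\leq C\nu(S_t)$. By \eqref{eq41},
\begin{equation}\label{eq42}
\nu(S_{t'})\leq C(t'-t)^{-q}\nu(S_t)^{q/2}\qquad\text{for }t'>t.
\end{equation}
Also, \eqref{eq41} for $v$ and Step 1 give $\nu(S_{1/4})\leq C\Lambda^{-q}$. We iterate \eqref{eq42} along $t_m=\frac12-2^{-m-2}$. As $q/2>1$, we get $\nu(S_{t_m})\to0$, provided that $\eps$ is smaller than a constant. Since $\nu$ charges every vertex of $P^3$, the set $S_{1/2}$ is empty.\vspace{0.1cm}

On $P^1$ we have $\phi=1$, and so $v\leq\frac12$. This means that $u\geq\sqrt{\eps/2}-\eps\geq\eps$ on $P^1\cap\mcC_n$.
\end{proof}

\begin{proof}[Proof of \textbf{(H)}]
Let $P_j$ be the $j$-cell containing $x$. Since $k^2>6$, we have $P_{j+2}^6\subset P_j^1$. Applying Lemma \ref{lemma42} at every second level up to $\delta n/2$ gives
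\[\osc(u,P_j^1)\leq Ck^{-\gamma j}\big(\|u\|_\infty+\|\Delta_nu\|_\infty\big),\qquad j\leq\delta n/2,\]
for some $\gamma>0$. Finally, $y\in P_j^1$ when $|x-y|\leq k^{-j}$.
\end{proof}

\section{The scaling limit}\label{sec5}
It remains to identify the forms of Theorem \ref{thm33}, and to pass from forms to processes.

\begin{proposition}\label{prop51}
There is $a>0$ such that, almost surely, $\mcE_n$ $\Gamma$-converges to $a\mcE$ along the full sequence.
\end{proposition}
\begin{proof}
\textit{Step 1. Every limit is a multiple of $\mcE$.} Given any sequence, pass to a subsequence along which $\bE\Phi_{n-j}(g)$ converges for all $j\geq0$ and $g\in C(K)$. Let $\mcE^{(j)}$ be the limit of $\mcE_{n-j}$ given by Theorem \ref{thm33}. The conductances inside a $j$-cell $Q$ of $V_n$ have the law of those on $V_{n-j}$. So their energies $\mcE^Q_{n-j}$ also $\Gamma$-converge almost surely to $\mcE^{(j)}$. We check \eqref{eq21}.

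Let $f_n\to f$ with $\mcE_n(f_n)\to\mcE^{(0)}(f)<\infty$. On $\Omega_n^0$, the large cluster of each $j$-cell $Q$ is part of $\mcC_n$. By fact (3), the restriction of $f_n$ to it, composed with $\Psi_Q$, converges to $f\circ\Psi_Q$. Dropping the edges between $j$-cells gives ``$\geq$'' in \eqref{eq21}.

For ``$\leq$'', apply Theorem \ref{thm33} (b) to $f\circ\Psi_Q$ in each $Q$, and put the functions together. The result converges to $f$. It equals $A_nf$ at both ends of every edge between two $j$-cells. By Lemma \ref{lemma22} (a), these edges contribute at most
\begin{equation}\label{eq51}
C_1\rho^j\sum_{Q\in V_j}\Gamma(f\circ\Psi_Q)(\partial V_{n-j}),
\end{equation}
which tends to $0$ by \textbf{(A1)}. This proves \eqref{eq21}. By \textbf{(A3)}, $\mcE^{(0)}=a\mcE$ for some $a>0$.\vspace{0.1cm}

\textit{Step 2. The multiple does not depend on the sequence.} Suppose that $a$ and $a'$ arise along two sequences. It suffices to prove $a'\leq a$. For $f\in\mcF$, put
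\[T_i(f)=\bE\min\big\{\mcE_i(v):v:V_i\to\bR,\ v=A_if\text{ on }\partial V_i\big\}+C_1\Gamma(f)(\partial V_i).\]
Then $T_i^{1/2}$ is a seminorm bounded by $C\mcE^{1/2}$. By Theorem \ref{thm33} (b) and bounded convergence,
\begin{equation}\label{eq52}
\limsup_iT_i(f)\leq a\mcE(f)\qquad\text{along the first sequence.}
\end{equation}

Let $h$ be as in \eqref{eq22}. For $Q\in V_j$, put $s_Q=\rho^{-j/2}\Gamma(h)(Q^2)^{1/2}+\tau^{-j}$. Then $\rho^j\sum_{Q\in V_j}s_Q^2\leq C$. We claim that the family
\[\mathcal K=\big\{s_Q^{-1}h\circ\Psi_Q:j\geq0,\ Q\in V_j\big\}\]
is totally bounded for the seminorm $\mcE^{1/2}$. Take a sequence of cells $Q$, and rescale so that $Q$ becomes $K$. The sets $Q^1$ have finitely many shapes, so we may assume that they all become the same set $G$. By \textbf{(A1)}, the rescaled functions $(h-h_Q)/s_Q$ have weak Laplacian bounded by $N$ inside $G$. By \textbf{(A2)}-(1) they are bounded and equicontinuous on $G$, so a subsequence converges uniformly. Let $w$ be the difference of two of them, and let $\psi$ be a cutoff of $K$ in $G$. Testing the equation for $w$ with $\psi^2w$ gives $\mcE(w|_K)\leq C\|w\|_\infty^2+C\|w\|_\infty$. This proves the claim.

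Let $\eta>0$. By the claim and \eqref{eq52}, we can fix $i$ with $T_i\leq a\mcE+\eta$ on $\mathcal K$. For $n$ in the second sequence, put $j=n-i$. In each $j$-cell $Q$, solve the minimization problem in $T_i(h\circ\Psi_Q)$, with values in the range of $h$ on $Q$. Put the solutions together to form $v_n$. Then $\|v_n-h\|_\infty\to0$, and by \eqref{eq51},
\[\bE\mcE_n(v_n)\leq\rho^j\sum_{Q\in V_j}T_i(h\circ\Psi_Q)\leq a\mcE(h)+\eta\rho^j\sum_{Q\in V_j}s_Q^2\leq a\mcE(h)+C\eta.\]
Almost surely $a'\mcE(h)\leq\liminf\mcE_n(v_n)$. By Fatou's lemma, $a'\mcE(h)\leq a\mcE(h)+C\eta$. As $\mcE(h)>0$ and $\eta$ is arbitrary, $a'\leq a$.

So $\bE\Phi_n(g)$ converges along the full sequence, and Theorem \ref{thm33} completes the proof.
\end{proof}

Let $X^n$ be the Markov chain on $\mcC_n$ with generator $\Delta_n$, for either choice of $\sigma$. Let $p^n_t(x,y)=P_x(X^n_t=y)/\mu_n(\{y\})$ be its heat kernel.

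\begin{theorem}\label{thm52}
Assume \textbf{(S)}, and put $D=a/\theta$. Almost surely the following hold.

(a). If $x_n\in\mcC_n$ converge to $z\in K$, then $X^n$ started at $x_n$ converges in law, in the Skorokhod topology, to $(B_{Dt})_{t\geq0}$ started at $z$.

(b). For all $0<t_0<t_1$,
\[\sup_{t_0\leq t\leq t_1}\ \max_{x,y\in\mcC_n}\big|p^n_t(x,y)-\theta^{-1}p_{Dt}(x,y)\big|\to0.\]

(c). For every $l$, the $l$-th eigenvalue of $-\Delta_n$ converges to that of $-D\Delta$.
\end{theorem}
\begin{proof}
(a). Let $g\in C(K)$. By Proposition \ref{prop51}, \eqref{eq35} and \textbf{(H)}, the functions $u_n=(1-\Delta_n)^{-1}A_ng$ converge uniformly on $\mcC_n$ to $u=(1-D\Delta)^{-1}g$. Hence $\Delta_nu_n$ converges uniformly to $D\Delta u$. The functions $u$ make up the domain of the Feller generator $D\Delta$. By \cite[Theorem 1.6.5]{EK}, the semigroups converge uniformly on continuous functions. By \cite[Theorem 4.2.11]{EK}, the processes converge.

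(b). Lemma \ref{lemma41} with $j=0$ and $\nu=\mu_n$, together with $\mu_n(V_n)\to\theta$, gives
\[\|f\|^2_{L^q(\mu_n)}\leq C\big(\mcE_n(f)+\|f\|^2_{L^2(\mu_n)}\big).\]
Since $q>2$, this Sobolev inequality implies $p^n_t\leq C(1+t^{-C})$; see \cite{V}. By the spectral theorem, $\partial_tp^n_t(x,\cdot)=\Delta_np^n_t(x,\cdot)$ is then bounded for $t\geq t_0$, uniformly in $n$. By \textbf{(H)} and symmetry, the kernels are asymptotically equicontinuous in $(t,x,y)$. So every subsequence has a uniformly convergent subsequence. The convergence of the semigroups and Lemma \ref{lemma26} identify its limit.

(c). By (b) and Lemma \ref{lemma26}, the heat traces converge for every $t>0$. They are the Laplace transforms of the eigenvalue counting measures, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{prop24}, \textbf{(S)} holds. Identify $V_n$ with the corner $k^nV_n$ of $\bG$, and take $\sigma_x=\sum_y\omega_{xy}$. By Lemma \ref{lemma25} (c), almost surely $\mcC_n\subset\mcC_{n+1}$ for all large $n$. A vertex of an infinite cluster lies in $\mcC_n$ for all large $n$. So there is exactly one infinite cluster.

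Fix a starting point in it, and an integer $l$. The process $k^{-n}X_{\tau^nt}$ has the same law as $k^lX^{n+l}_{\tau^{-l}t}$ until it reaches the far faces of the box. By Theorem \ref{thm52} (a), the latter converges to $k^lB_{D\tau^{-l}t}$, started at the origin. This has the law of $\widetilde B_{Dt}$ until it leaves $[0,k^l)^d$. Since $\widetilde B$ does not explode \cite{BB2}, the theorem follows by letting $l\to\infty$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop24}}\label{appA}
We adapt the usual block renormalization of percolation theory. The geometric input is that the edges of the cubes form a network with no cut point.

\begin{lemma}\label{lemmaA1}
There is $\eps_0>0$, depending only on $K$, such that \textbf{(S)} holds as soon as $q_i\leq\eps_0$ for one $i$.
\end{lemma}
\begin{proof}
Fix $l_1$ with $k^{l_1}\geq100$, and let $2l_1\leq l<4l_1$. We show that $q_{i+l}\leq C_*q_i^2$. Let $P\in V_j$ with $j+l\leq n$. Call $(j+l)$-cells \emph{small} and $(j+l_1)$-cells \emph{medium}. Small cells $Q,Q'$ are independently good if $Q^3$ and $Q'^3$ share no vertex. So, outside an event of probability $C_*q^2_{n-j-l}$, all bad small cells in $P^2$ lie in one open cube $U$ of side $10k^{-j-l}$. We claim that $P$ is then good.

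Let $\Sigma\subset K$ be the union of the one-dimensional edges of the medium cubes in $P^2$. The edge graph of a cube is $2$-connected, and cubes that share a face share an edge. So $\Sigma$ is $2$-connected. The set $\Sigma\cap U$ is empty, or a short piece of one edge, or a small star at one corner. Hence $\Sigma\setminus U$ is connected. So is its union $Y$ with the medium cells of $P^2$ that miss $U$.

The small cells of $P^2$ that meet $Y$ are good, and they are connected by touching. So their vertices that escape at level $j+l$ are all joined in $P^3$, in one cluster $\mathcal B$. Each $j$-cell in $P^1$ has two corners in $Y$. It therefore contains a vertex of $\mathcal B$ that escapes at level $j$. Conversely, let a vertex of $P^1$ escape at level $j$. Its escape path, stopped at distance $k^{-j}/4$, lies in $P^2$ and cannot stay in the medium cells that meet $U$. A vertex of the path outside these cells escapes at level $j+l$, and so belongs to $\mathcal B$. This proves the claim.

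Take $\eps_0=1/(2C_*)$. If $q_{i_0}\leq\eps_0$, iteration gives $C_*q_i\leq2^{-2^m}$ with $m=\lfloor(i-i_0)/(2l_1)\rfloor$, whenever $m\geq1$. This is \textbf{(S)}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop24}]
An $n$-cell $Q$ is good if all edges in $Q^3$ are open. So $q_0\leq C(1-p)$, and Lemma \ref{lemmaA1} settles case (ii).

In case (i) we show that $q_i\to0$. Now $\bG$ is a subgraph of $\mathbb Z^2$. Call a copy of $V_i$ an \emph{$i$-block}, and two $i$-blocks sharing a side a \emph{domino}. We use Harris' inequality freely.\vspace{0.1cm}

\textit{Step 1. Corners are connected.} The corner vertex of $\bG$ lies in an infinite cluster with positive probability. By the diagonal symmetry, the lower left corner of an $i$-block is joined inside the block to the right side with probability at least $c$. Likewise the lower right corner is joined to the left side. Two such paths meet. So any two adjacent corners of a block are joined inside it with probability at least $c^2$.\vspace{0.1cm}

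\textit{Step 2. Dominoes are crossed.} Consider a horizontal domino of $i$-blocks, and let $z$ be the midpoint of its lower side. For $s\leq i$, let $D_s$ be the domino formed by the two $s$-blocks at $z$. Chain Step 1 along the $(s-1)$-blocks on the left, upper and right borders of $D_s$. With probability at least $c$, this gives an open arch in $D_s\setminus D_{s-1}$ that starts and ends on the lower side and encloses $D_{s-1}$. These events are independent for different $s$.

Let $t=\lfloor i/2\rfloor$. With probability tending to $1$, there is such an arch for some $t<s<i$. By the zero-one law, the corner $t$-block of $\bG$ meets an infinite cluster with probability tending to $1$. By the square root trick and symmetry, with probability tending to $1$, the left half of $D_t$ is joined to the left end of the domino, and the right half to the right end, within their own $i$-blocks. Both paths meet the arch. So a domino is crossed lengthwise with probability tending to $1$. In particular, so is a block, in either direction.\vspace{0.1cm}

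\textit{Step 3. Cells are good.} Let $Q\in V_j$, and fix $l$ with $k^l\geq20$. Suppose that every $(j+l)$-cell in $Q^2$ is crossed in both directions, and that every domino of these cells is crossed lengthwise. By Step 2, this has probability tending to $1$ as $n-j\to\infty$. By planarity, all these crossings lie in one open cluster of $Q^2$. It contains a lengthwise crossing of every run of consecutive cells in a row or a column, and an escaping vertex in every $j$-cell. An escape path at level $j$ from $Q^1$ crosses such a run from side to side, so it meets this cluster. Hence $Q$ is good.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AO} S. Alexander and R. Orbach, \emph{Density of states on fractals: ``fractons''}, J. Physique Lett. 43 (1982).
\bibitem{An} R. Anttila, \emph{An approach to sub-Gaussian heat kernel estimates via analysis on metric spaces}, arXiv:2509.04155.
\bibitem{B} M. T. Barlow, \emph{Random walks on supercritical percolation clusters}, Ann. Probab. 32 (2004).
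\bibitem{BB1} M. T. Barlow and R. F. Bass, \emph{The construction of Brownian motion on the Sierpinski carpet}, Ann. Inst. H. Poincar\'e Probab. Statist. 25 (1989).
\bibitem{BB2} M. T. Barlow and R. F. Bass, \emph{Brownian motion and harmonic analysis on Sierpinski carpets}, Canad. J. Math. 51 (1999).
\bibitem{BBK} M. T. Barlow, R. F. Bass and T. Kumagai, \emph{Stability of parabolic Harnack inequalities on metric measure spaces}, J. Math. Soc. Japan 58 (2006).
\bibitem{BBKT} M. T. Barlow, R. F. Bass, T. Kumagai and A. Teplyaev, \emph{Uniqueness of Brownian motion on Sierpi\'nski carpets}, J. Eur. Math. Soc. 12 (2010).
\bibitem{BH} M. T. Barlow and B. M. Hambly, \emph{Parabolic Harnack inequality and local limit theorem for percolation clusters}, Electron. J. Probab. 14 (2009).
\bibitem{BHHW} M. T. Barlow, K. Hattori, T. Hattori and H. Watanabe, \emph{Weak homogenization of anisotropic diffusion on pre-Sierpi\'nski carpets}, Comm. Math. Phys. 188 (1997).
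\bibitem{BeB} N. Berger and M. Biskup, \emph{Quenched invariance principle for simple random walk on percolation clusters}, Probab. Theory Related Fields 137 (2007).
\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford Univ. Press, 2013.
\bibitem{CC} S. Cao and Z.-Q. Chen, \emph{Convergence of resistances on generalized Sierpi\'nski carpets}, preprint, 2024.
\bibitem{CCQ} S. Cao, Z.-Q. Chen and H. Qiu, \emph{Homogenization of anisotropic diffusion on pre-Sierpi\'nski carpets}, arXiv:2609.04936.
\bibitem{CQ} S. Cao and H. Qiu, \emph{Dirichlet forms on unconstrained Sierpinski carpets}, arXiv:2104.01529.
\bibitem{CHK} D. A. Croydon, B. M. Hambly and T. Kumagai, \emph{Time-changes of stochastic processes associated with resistance forms}, Electron. J. Probab. 22 (2017).
\bibitem{D} G. Dal Maso, \emph{An Introduction to $\Gamma$-Convergence}, Birkh\"auser, 1993.
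\bibitem{DM} G. Dal Maso and L. Modica, \emph{Nonlinear stochastic homogenization}, Ann. Mat. Pura Appl. 144 (1986).
\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.
\bibitem{GHL} A. Grigor'yan, J. Hu and K.-S. Lau, \emph{Generalized capacity, Harnack inequality and heat kernels of Dirichlet forms on metric measure spaces}, J. Math. Soc. Japan 67 (2015).
\bibitem{HW} Y. Higuchi and X.-Y. Wu, \emph{Uniqueness of the critical probability for percolation in the two dimensional Sierpi\'nski carpet lattice}, Kobe J. Math. 25 (2008).
\bibitem{Hi} M. Hino, \emph{Upper estimate of martingale dimension for self-similar fractals}, Probab. Theory Related Fields 156 (2013).
\bibitem{HK} M. Hino and T. Kumagai, \emph{A trace theorem for Dirichlet forms on fractals}, J. Funct. Anal. 238 (2006).
\bibitem{Ka} N. Kajino, \emph{An elementary proof that walk dimension is greater than two for Brownian motion on Sierpi\'nski carpets}, Bull. Lond. Math. Soc. 55 (2023).
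\bibitem{Ku} T. Kumagai, \emph{Percolation on pre-Sierpinski carpets}, in New Trends in Stochastic Analysis, World Scientific, 1997.
\bibitem{KK} T. Kumagai and S. Kusuoka, \emph{Homogenization on nested fractals}, Probab. Theory Related Fields 104 (1996).
\bibitem{KZ} S. Kusuoka and X. Y. Zhou, \emph{Dirichlet forms on fractals: Poincar\'e constant and resistance}, Probab. Theory Related Fields 93 (1992).
\bibitem{MP} P. Mathieu and A. Piatnitski, \emph{Quenched invariance principles for random walks on percolation clusters}, Proc. R. Soc. A 463 (2007).
\bibitem{SS} V. Sidoravicius and A.-S. Sznitman, \emph{Quenched invariance principles for walks on clusters of percolation or among random conductances}, Probab. Theory Related Fields 129 (2004).
\bibitem{St} G. Stampacchia, \emph{Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus}, Ann. Inst. Fourier 15 (1965).
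\bibitem{V} N. Th. Varopoulos, \emph{Hardy--Littlewood theory for semigroups}, J. Funct. Anal. 63 (1985).
\end{thebibliography}

\end{document}
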